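\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cN}{\mathcal N}
\newcommand{\Ab}{\overline{\mathcal A}}
\newcommand{\Ot}{\widetilde\Omega}
\newcommand{\HH}{\mathrm H}
\newcommand{\Cusp}{\mathrm{Cusp}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sHom}{\mathcal Hom}

\title{Lifting Siegel modular forms at all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

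\begin{small}
We prove that Kodaira--Akizuki--Nakano vanishing holds for smooth projective schemes over the Witt vectors, in every residue characteristic, up to torsion killed by an explicit integer depending only on the dimension. It is enough that the line bundle be nef on the special fibre and ample on the generic fibre. As a consequence, an explicit integer depending only on the genus $g$ kills the obstruction to lifting Siegel cusp forms of any weight $k\geq g+2$ and any level $n\geq3$, over any $\Z[1/n]$-algebra. For vector-valued forms we obtain a uniform bound in a cone of shape $k_1\leq pk_g$, and we show that for odd $p$ the slope of this cone cannot be increased.
\end{small}

\bigskip

Stroh \cite{St} showed that cusp forms modulo $p$ of genus $g=2$ or $3$ and weight $k\geq g+2$ lift to characteristic zero when $p\geq g(g+1)/2$, and Lan and Suh \cite{LS1} removed the restriction on the genus (see also \cite{GM}). Vector-valued weights that are small with respect to $p$ are treated in \cite{LS2}, and further weights, for $p\geq g^2$, by Alexandre \cite{Al}. These works rely on the decomposition of the de Rham complex of Deligne and Illusie \cite{DI,EV}, which requires $p$ to be at least the dimension and can fail otherwise \cite{Pe}. We give a substitute that is valid at every prime. Its two ingredients are Bhatt's almost vanishing theorem \cite{Bh1,Bh2} and the integral Hodge--Tate complex of Bhatt, Morrow and Scholze \cite{BMS}. The first was applied to rational completed cohomology by Lan and Pan \cite{LP}. Ishizuka and Yoshikawa \cite{IY} recently obtained an Akizuki--Nakano theorem in mixed characteristic for globally $+$-regular schemes; we need no hypothesis of that kind.

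\section{Statement of the results}

Fix $g\geq2$ and $n\geq3$. Let $\Ab$ be a smooth projective toroidal compactification over $\Z[1/n]$ of the Siegel variety of genus $g$ and principal level $n$, whose boundary $D$ has simple normal crossings. Let $E$ be the Hodge bundle and $\omega=\det E$. A \emph{weight} is a sequence of integers $\kappa=(k_1\geq\dots\geq k_g)$. It determines a vector bundle $V_\kappa$ (see \S\ref{ss:flags}), with $V_{(1,0,\dots,0)}=E$ and $V_{(k,\dots,k)}=\omega^k$. For a $\Z[1/n]$-module $\Lambda$ put
\[
\Cusp(n,\kappa,\Lambda)=\HH^0(\Ab,V_\kappa(-D)\otimes\Lambda).
\]
For an integer $d\geq1$ put
\[
N(d)=d!\prod_{p\ \mathrm{prime}}p^{\lfloor d/(p-1)\rfloor}.
\]
The prime factors of $N(d)$ are at most $d+1$.

\begin{theorem}\label{th:scalar}
Let $k\geq g+2$ and $d=g(g+1)/2$. For every $\Z[1/n]$-module $\Lambda$, the integer $N(d)$ kills $\HH^j(\Ab,\omega^k(-D)\otimes\Lambda)$ for all $j>0$. It also kills the cokernel of the injection
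\[
\Cusp(n,k,\Z[1/n])\otimes\Lambda\longrightarrow\Cusp(n,k,\Lambda).
\]
\end{theorem}

The bound is independent of the level and of the weight. It shows that, at every prime, liftability can be tested at a fixed finite precision.

\begin{corollary}\label{cor:finite}
Let $k\geq g+2$, let $p$ be any prime not dividing $n$, and let $e=v_p(N(g(g+1)/2))$. A cusp form of weight $k$ over $\Z/p^r$ lifts to $\Z_p$ if and only if it lifts to $\Z/p^{r+e}$.
\end{corollary}

Indeed, let $\partial_r\colon\Cusp(n,k,\Z/p^r)\to\HH^1(\Ab,\omega^k(-D)\otimes\Z_p)$ be the obstruction map. For a form $f$ over $\Z/p^{r+e}$ we have $\partial_r(f\bmod p^r)=p^e\partial_{r+e}(f)=0$.

We turn to general weights. For $1\leq i\leq g$ put
\[
a_i=\#\{j:k_j>k_i\},\qquad b_i=\#\{j:k_j\geq k_i\},\qquad\lambda_i=k_i-1-a_i-b_i .
\]
Thus $\lambda_i=k-g-1$ for a scalar weight, and $\lambda_i=k_i-2i$ if the $k_i$ are distinct. Put
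\[
d_\kappa=\frac{g(g+1)}2+\#\{(i,j):k_i>k_j\}\leq g^2,\qquad
\theta=\begin{cases}1/(p-1)&\text{if }p>2,\\ 2&\text{if }p=2.\end{cases}
\]

\begin{theorem}\label{th:vector}
Let $p$ be any prime not dividing $n$, and let $\kappa$ be a weight with $\lambda_g\geq1$. Put
\[
e=v_p(d_\kappa!)+\Big\lfloor\frac{d_\kappa}{p-1}+\theta\sum_{i=1}^g\max(0,\lambda_i-p\lambda_g)\Big\rfloor .
\]
For every $\Z_{(p)}$-module $\Lambda$, the integer $p^e$ kills $\HH^j(\Ab,V_\kappa(-D)\otimes\Lambda)$ for all $j>0$, and the cokernel of $\Cusp(n,\kappa,\Z[1/n])\otimes\Lambda\to\Cusp(n,\kappa,\Lambda)$.
\end{theorem}

Since $\lambda_1\leq k_1-2$ and $\lambda_g\geq k_g-2g$, we obtain the following.

\begin{corollary}\label{cor:cone}
Suppose that $p\nmid n$, $k_g>2g$ and $k_1\leq p(k_g-2g)+2$. Then $N(g^2)$ kills all the groups of Theorem~\ref{th:vector}. In particular, if $p>g^2+1$, every cusp form modulo $p$ of weight $\kappa$ lifts to characteristic zero.
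\end{corollary}

Theorem~\ref{th:vector} shows that the torsion has bounded exponent along every ray of weights with $0<k_1\leq pk_g$. This is false just outside that cone.

\begin{theorem}\label{th:sharp}
Let $p\nmid n$ be odd, and let $k_1>\dots>k_g>0$ with $\gamma=k_1-pk_g>0$. If $g\geq3$, suppose also that $k_1-k_2>\gamma/2$ and $k_{g-1}-k_g>\gamma/(2p)$. Let $r\geq1$. For all sufficiently divisible $m$, the group $\HH^1(\Ab,V_{m\kappa}(-D))$ has an element of order $p^r$. In particular, some cusp forms modulo $p$ of weight $m\kappa$ do not lift.
\end{theorem}

For $g=2$ and $p$ odd, the exponent is therefore bounded along a ray with $k_2>0$ if and only if $k_1\leq pk_2$.

Theorems~\ref{th:scalar} and~\ref{th:vector} come from a general vanishing theorem. Let $\F$ be an algebraically closed field of characteristic $p$, $W=W(\F)$ and $K=W[1/p]$. In \S\ref{ss:delta} we attach a real number $\delta(L)\geq0$ to every line bundle $L$ on a projective flat $W$-scheme that is ample on the generic fibre. It is zero if $L$ is nef on the special fibre.

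\begin{theorem}\label{th:general}
Let $X$ be smooth and projective over $W$, of pure relative dimension $d$, and let $L$ be a line bundle on $X$ that is ample on $X_K$. For $i+j>d$ and $r\geq1$, the groups $\HH^j(X,\Omega^i_{X/W}\otimes L)$ and $\HH^j(X,\Omega^i_{X/W}\otimes L/p^r)$ are killed by $p^e$, where
\[
e=v_p(d!)+\Big\lfloor\frac d{p-1}+\delta(L)\Big\rfloor .
\]
If $L$ is nef on the special fibre, they are thus killed by $N(d)$, and they vanish for $p>d+1$.
\end{theorem}

\begin{remark}
The assertion for nef line bundles goes beyond \cite{DI} even for large $p$. For instance, if $p>d+1$ and $\Omega^d_{X/W}$ is nef on $X_\F$ and ample on $X_K$, the two fibres have the same $m$-th plurigenus for all $m\geq2$. Proposition~\ref{prop:KV} is a version with boundary. It is a case of the Kawamata--Viehweg theorem in characteristic $p$, whose absence is noted in \cite[11.6]{EV} and \cite{St}.
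\end{remark}

\begin{remark}
Our constants are not optimal. For ample $L$, \cite{DI} also covers the primes $p=d$ and $p=d+1$. We do not treat arbitrary nef and big line bundles, nor non-cuspidal forms, nor the non-scalar weights with $k_g<g+2+a_g$.
\end{remark}

\section{Ampleness and vanishing}

Let $C$ be the completed algebraic closure of $K$, with valuation $v$ normalized by $v(p)=1$. For rational $c\geq0$, we write $p^c$ for an element of $\cO_C$ of valuation $c$. A module is \emph{almost zero} if it is killed by $p^\varepsilon$ for all $\varepsilon>0$. On a projective flat $W$-scheme, \emph{nef} means nef on the special fibre. The sum of a nef and an ample line bundle is then ample, so a nef line bundle is also nef on the generic fibre. We use additive notation for $\Q$-line bundles.

\subsection{Distance to ampleness}\label{ss:delta}

Let $X$ be projective and flat over $W$, and let $L$ be a line bundle with $L_K$ ample. If $s\in\HH^0(X,L^m)$ and $x\in X(\cO_C)$, then $x^*s$ lies in a free $\cO_C$-module of rank one, so it has a valuation $v(s(x))\in[0,\infty]$. Put
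\[
\delta_m(L)=\sup_{x\in X(\cO_C)}\ \min_{s\in\HH^0(X,L^m)}v(s(x)).
\]
This is finite for large $m$, because the base ideal of $L^m$ then contains a power of $p$. It is subadditive in $m$. Hence
\[
\delta(L)=\lim_m\delta_m(L)/m=\inf_m\delta_m(L)/m
\]
exists and is finite. The function $\delta$ is homogeneous, so it extends to $\Q$-line bundles. It is subadditive, it vanishes on ample bundles, and it does not increase under finite pullback.

Suppose that $X$ is smooth and connected, and let $c\geq0$ be rational. We call a line bundle $L$ on $X$ \emph{$c$-nef} if there exist
\begin{itemize}
\item an integral projective flat $W$-scheme $Z$ and a morphism $\varphi\colon Z\to X$ such that $\varphi_K$ is finite and surjective;
\item a nef invertible subsheaf $M\subset\varphi^*L$ such that, for every $z\in Z(\cO_C)$, the image of $z^*M$ contains $p^cz^*\varphi^*L$.
\end{itemize}
In that case $M_K=\varphi^*L_K$, so $L_K$ is nef.

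\begin{lemma}\label{lem:delta}
\textup{(i)} If $L$ is nef and $L_K$ is ample, then $\delta(L)=0$.

\textup{(ii)} If $L$ is $c$-nef and $A$ is an ample $\Q$-line bundle on $X$, then $\delta(L+A)\leq c$.
\end{lemma}

\begin{proof}
(i) Let $H$ be ample, and choose $b$ with $(bL-H)_K$ ample. For all $m\geq0$ the bundle $mL+H$ is ample, so $(m+b)\delta(L)\leq\delta(bL-H)$. Let $m$ tend to infinity.

(ii) Choose $a>0$ such that $aA$ is a line bundle. The bundle $B=aM+a\varphi^*A$ on $Z$ is nef, and ample on $Z_K$. By (i), for any $\varepsilon>0$ there is $m$ with $\delta_m(B)<m\varepsilon$. Fix $x\in X(\cO_C)$. Only finitely many points $z\in Z(\cO_C)$ lie above $x$. For each of them, the sections of $B^m$ whose valuation at $z$ is not minimal form a proper submodule containing $p\,\HH^0(Z,B^m)$. As $\F$ is infinite, one section $s$ has valuation $<m\varepsilon$ at all these points.

View $s$ as a section of $\varphi^*(ma(L+A))$. Its valuation is $\geq0$ everywhere, and $<m(\varepsilon+ac)$ above $x$. Let $t$ be the degree of $\varphi_K$. Since $X_K$ is normal, $s$ has a norm $s'\in\HH^0(X_K,tma(L+A))$. The value of $s'$ at any $C$-point is a product of $t$ values of $s$ above that point. So $s'$ has valuation $\geq0$ at all $\cO_C$-points, and it extends to $X$ because $X$ is smooth. Moreover $v(s'(x))<tm(\varepsilon+ac)$. As $x$ was arbitrary, $a\,\delta(L+A)\leq\varepsilon+ac$.
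\end{proof}

\subsection{Almost vanishing}

Let $X$ and $L$ be as in Theorem~\ref{th:general}. Let $\cX$ be the adic space of $X_C$, and let $L^+$ be the invertible $\cO^+$-module on $\cX_{\text{\'et}}$ obtained by pulling back $L$.

We use two results of Zavyalov \cite[\S\S1.2--1.4]{Za}. Let $P$ be any projective flat $W$-model of $X_K$, put $P_0=P\otimes\cO_C/p$, and let $t\colon\cX_{\text{\'et}}\to P_{0,\mathrm{Zar}}$ be the specialization map.
\begin{itemize}
\item The sheaves $\mathcal H^b=\mathrm R^bt_*(\cO^+/p)$ are quasi-coherent and almost coherent. They are almost zero for $b>d$.
\item For every $\varepsilon>0$ there is a map $\mathcal G\to\mathcal H^b$, with $\mathcal G$ finitely presented, whose kernel and cokernel are killed by $p^\varepsilon$.
\end{itemize}

The next proposition is a variant of Bhatt's theorem \cite[\S11.2]{Bh2} (see also \cite{Bh1} and \cite[\S2]{LP}). The idea of combining Serre vanishing with Frobenius on $\cO^+/p$ is his. We need upper bounds on the degree and an explicit error, so we give the proof.

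\begin{proposition}\label{prop:almost}
For $j>d$, $r\geq1$ and rational $c>\delta(L)$, the group $\HH^j(\cX_{\text{\rm\'et}},L^+/p^r)$ is killed by $p^c$.
\end{proposition}

\begin{proof}
Choose a rational $c'$ with $\delta(L)<c'<c$, and a power $q$ of $p$ such that $L_K^q$ is very ample and $\delta_q(L)\leq qc'$. Let $P$ be the closure of $X_K$ in $\PP(\HH^0(X,L^q))$. The pullback $N^+$ of $\cO_P(1)$ to $\cX$ is the $\cO^+$-submodule of $(L^+)^{\otimes q}$ generated by $\HH^0(X,L^q)$. If $\ell$ is a local generator of $L^+$, then $N^+$ is locally generated by $f\ell^q$, where $f$ divides $p^{qc'}$ in $\cO^+$.

The function $f$ is invertible in $\cO$, so it has $q$-th roots locally for the \'etale topology. The sections $f^{1/q}\ell$ generate a well-defined invertible $\cO^+$-module $M^+$, and
\[
p^{c'}L^+\subset M^+\subset L^+,\qquad (M^+)^{\otimes q}=N^+ .
\]
Multiplication by $p^{c'}$ on $L^+/p^r$ factors through $M^+/p^r$. It is therefore enough to show that $\HH^j(\cX,M^+/p^r)$ is almost zero.

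A finitely presented sheaf $\mathcal G$ on $P_0$ descends to $P\otimes\cO_{K'}/p$ for some finite extension $K'/K$, and $\cO_C/p$ is flat over $\cO_{K'}/p$. Thus $\HH^a(P_0,\mathcal G(m))=0$ for $a>0$ and $m$ large. In the spectral sequence
\[
\HH^a(P_0,\mathcal H^b(m))\Longrightarrow\HH^{a+b}(\cX,(N^+)^{\otimes m}/p),
\]
each term of total degree $j>d$ has $a>0$ or $b>d$. By the two results recalled above, for each rational $\varepsilon>0$ the group $\HH^j(\cX,(N^+)^{\otimes m}/p)$ is killed by $p^\varepsilon$ once $m$ is large.

Take such an $m$ which is a power of $p$, and put $q'=qm$. The map $u\mapsto u^{\otimes q'}$ induces an isomorphism of abelian sheaves
\[
M^+/p^{1/q'}\xrightarrow{\ \sim\ }(N^+)^{\otimes m}/p .
\]
Injectivity is seen on valuations. For surjectivity, a section $u$ of $\cO^+$ is zero modulo $p$ where $|u|\leq|p|$, and has a $q'$-th root \'etale locally where $|u|\geq|p|$. This isomorphism takes multiplication by $p^{\varepsilon/q'}$ to multiplication by $p^\varepsilon$. So $\HH^j(\cX,M^+/p^{1/q'})$ is killed by $p^{\varepsilon/q'}$. The sheaf $M^+/p^r$ has a filtration with $rq'$ graded pieces, each isomorphic to $M^+/p^{1/q'}$. Hence $\HH^j(\cX,M^+/p^r)$ is killed by $p^{r\varepsilon}$, and $\varepsilon$ was arbitrary.
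\end{proof}

\subsection{Proof of Theorem~\ref{th:general}}

Let $\fX$ be the $p$-adic completion of $X_{\cO_C}$ and $\nu\colon\cX_{\text{pro\'et}}\to\fX_{\mathrm{Zar}}$ the projection. Let $\zeta$ be a primitive $p$-th root of unity. Put
\[
R=\mathrm R\nu_*\widehat\cO^+,\qquad\Ot=\mathrm L\eta_{\zeta-1}R,\qquad\Omega^i=\Omega^i_{X/W}\otimes\cO_\fX .
\]
We trivialize the Breuil--Kisin twist, and use the following facts from \cite{BMS}.
\begin{itemize}
\item[(a)] $\Ot$ is a commutative algebra in $D(\cO_\fX)$, and its cohomology is the exterior algebra $\Omega^\bullet$ (Theorem~8.3 and Corollary~8.13).
\item[(b)] $\tau^{\leq1}\Ot\simeq\widehat{\mathbb L}_{\fX/\Z_p}[-1]$, compatibly with the maps to $\Omega^1[-1]$ (Proposition~8.15).
\item[(c)] There are maps $\Ot\to\tau^{\leq d}R\to\Ot$ whose composite is $(\zeta-1)^d$ (Lemma~6.9).
\item[(d)] The cohomology sheaves of $R$ in degrees $>d$ are almost zero (almost purity, \S8).
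\end{itemize}

The completed cotangent complex of $W$ over $\Z_p$ is zero. Functoriality for $\fX\to X$ therefore gives a section $\Omega^1\to\widehat{\mathbb L}_{\fX/\Z_p}$ of the projection to $\Omega^1$. By (b) we obtain a map $\Omega^1[-1]\to\Ot$ inducing the identity in degree one. As in \cite{DI} we antisymmetrize, but we do not divide by $i!$. This gives
\[
\sigma_i\colon\Omega^i[-i]\longrightarrow(\Omega^1[-1])^{\otimes i}\longrightarrow\Ot^{\otimes i}\longrightarrow\Ot ,
\]
which induces $\pm i!$ in degree $i$ by (a). Next consider
\[
\Ot\otimes\Omega^{d-i}[i-d]\xrightarrow{1\otimes\sigma_{d-i}}\Ot\otimes\Ot\longrightarrow\Ot\longrightarrow\Omega^d[-d].
\]
Since $\sHom(\Omega^{d-i},\Omega^d)=\Omega^i$, this is adjoint to a map $\rho_i\colon\Ot\to\Omega^i[-i]$, which induces $\pm(d-i)!$ in degree $i$. An endomorphism of $\Omega^i[-i]$ is determined by its effect on cohomology. By (c), the composite
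\[
\Omega^i[-i]\xrightarrow{\sigma_i}\Ot\longrightarrow\tau^{\leq d}R\longrightarrow\Ot\xrightarrow{\rho_i}\Omega^i[-i]
\]
is thus multiplication by $\pm\,i!\,(d-i)!\,(\zeta-1)^d$. This element divides $d!\,(\zeta-1)^d$.

Tensor with $L/p^r$ in the derived sense and take cohomology in degree $i+j$. The outer terms become $T\otimes_W\cO_C$, where $T=\HH^j(X,\Omega^i_{X/W}\otimes L/p^r)$. By (d), the projection formula and \cite[Corollary~3.17]{Sc}, the middle term becomes almost isomorphic to $\HH^{i+j}(\cX_{\text{\'et}},L^+/p^r)$. Now $i+j>d$, so Proposition~\ref{prop:almost} shows that $T\otimes\cO_C$ is killed by every element of valuation
\[
>v(d!)+\frac d{p-1}+\delta(L).
\]
If $T$ has a direct summand $W/p^a$, the integer $a$ is at most this number. So $p^eT=0$.

Finally $\HH^j(X,\Omega^i_{X/W}\otimes L)/p^r$ injects into $T$ for all $r$, so the finitely generated module $\HH^j(X,\Omega^i_{X/W}\otimes L)$ is killed by $p^e$ as well. The last assertion of the theorem follows from Lemma~\ref{lem:delta}(i). \qed

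\subsection{Adding a boundary}

\begin{proposition}\label{prop:KV}
Let $X$ be smooth, projective and connected over $W$, of relative dimension $d$, and let $L$ be $c$-nef. Suppose that $(L-\Delta)_K$ is ample for some effective $\Q$-divisor $\Delta$ supported on a relative simple normal crossings divisor. Then, for $j>0$ and $r\geq1$, the group $\HH^j(X,\Omega^d_{X/W}\otimes L/p^r)$ is killed by $p^e$, where $e=v(d!)+\lfloor d/(p-1)+c\rfloor$.
\end{proposition}

\begin{proof}
Choose an ample $\Q$-line bundle $A$ with $(L-\Delta-A)_K$ ample. For rational $0<u<1$ write
\[
L-u\Delta=\big((1-u)L+uA\big)+u(L-\Delta-A).
\]
This is ample on $X_K$, and Lemma~\ref{lem:delta}(ii) gives
\[
\delta(L-u\Delta)\leq(1-u)c+u\,\delta(L-\Delta-A).
\]
We can therefore choose $u$ such that
\[
\lfloor d/(p-1)+\delta(L-u\Delta)\rfloor\leq\lfloor d/(p-1)+c\rfloor
\]
and $u\Delta=\sum(m_\alpha/m)D_\alpha$, where $p\nmid m$, $0\leq m_\alpha<m$, and the $D_\alpha$ are the components of the support.

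We use Kawamata's covering construction (compare \cite[3.19]{EV}). Let $H$ be a sufficiently ample line bundle. By Bertini's theorem on $X_\F$ and by lifting sections, there are divisors $H_{\alpha,1},\dots,H_{\alpha,d}\in|mH-D_\alpha|$ such that $\sum D_\alpha+\sum H_{\alpha,l}$ has relative simple normal crossings. Let $f\colon X'\to X$ be the normalization in the field obtained by extracting $m$-th roots of all the sections of $H^m$ that define the divisors $D_\alpha+H_{\alpha,l}$. Its degree is prime to $p$. A point of $D_\alpha$ lies outside at least one $H_{\alpha,l}$. So, \'etale locally, $f$ extracts an $m$-th root of the equation of each component through the given point. Hence $X'$ is smooth over $W$, and $f^*D_\alpha=mD'_\alpha$.

The line bundle $L'=f^*L(-\sum m_\alpha D'_\alpha)=f^*(L-u\Delta)$ is ample on $X'_K$, and $\delta(L')\leq\delta(L-u\Delta)$. Pullbacks of top forms vanish to order $m-1\geq m_\alpha$ along $D'_\alpha$. Pullback and trace thus give maps
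\[
\Omega^d_{X/W}\otimes L\longrightarrow f_*(\Omega^d_{X'/W}\otimes L')\longrightarrow\Omega^d_{X/W}\otimes L .
\]
Their composite is $\deg f$, a unit. We conclude by Theorem~\ref{th:general} for $(X',L')$.
\end{proof}

\section{Proof of Theorems~\ref{th:scalar} and~\ref{th:vector}}

Fix a prime $p\nmid n$ and take $\F=\overline{\F}_p$. Until \S\ref{ss:end} we replace $\Ab$ by one of the connected components of $\Ab\otimes W$.

\subsection{Toroidal compactifications and flags}\label{ss:flags}

The scheme $\Ab$ carries a semi-abelian scheme $G$ with $E=(\Lie G)^\vee$. The Kodaira--Spencer map identifies $\Sym^2E$ with $\Omega^1_{\Ab}(\log D)$, so the canonical bundle is $\omega^{g+1}(-D)$. There is an effective divisor $D'$ with support $D$ such that $\omega-tD'$ is ample for all small rational $t>0$. For these facts see \cite[IV.6.7, V.5.8]{FC} and \cite{LS2}.

Given $\kappa$, let $J=\{a<g:k_a>k_{a+1}\}$. Let $\pi\colon Y\to\Ab$ be the bundle of flags of quotients $E\to Q_a$, of ranks $a\in J$. It is smooth and projective over $W$, of relative dimension $d_\kappa$. Call a non-increasing sequence $\mu\in\Z^g$ \emph{adapted} if $\mu_a=\mu_{a+1}$ for all $a<g$ outside $J$. For such $\mu$ put
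\[
L_\mu=\omega^{\mu_g}\otimes\bigotimes_{a\in J}(\det Q_a)^{\mu_a-\mu_{a+1}} .
\]
We use the same formula for sequences that are not monotone. By definition $V_\kappa=\pi_*L_\kappa$; this definition makes sense over $\Z[1/n]$. By Kempf's theorem, $V_\kappa$ is locally free, commutes with base change, and has the same cohomology as $L_\kappa$, also after twisting by $\cO(-D)$.

The relative canonical bundle of $\pi$ corresponds to the sequence $(a_i+b_i-g)_i$. Hence
\begin{equation}\label{eq:adj}
L_\kappa(-D)=\Omega^{d_\kappa}_{Y/W}\otimes L_\lambda ,
\end{equation}
and $\lambda$ is adapted with $L_\lambda$ relatively ample. We shall use that the sum of a nef and $\pi$-ample $\Q$-line bundle with the pullback of an ample one is ample.

\subsection{Positivity in characteristic $p$}

The next argument, which divides by the positive part of the Lie algebra, is modelled on work of Yuan \cite{Yu} (see also \cite{Ro}). For unitary Shimura varieties, the ample cone is determined in \cite{Ya}.

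\begin{lemma}\label{lem:nef}
If $\mu$ is adapted and $\mu_1\leq p\mu_g$, then $L_\mu$ is nef.
\end{lemma}

\begin{proof}
Let $\Gamma\to Y_\F$ be a morphism from a smooth proper connected curve. Every semi-abelian scheme $G'$ over $\Gamma$ satisfies $\deg\Lie G'\leq0$. This follows from \cite[V.2.1]{FC} if the generic fibre is abelian. In general the maximal torus of the generic fibre extends to a subtorus \cite[I.2.9]{FC}, whose Lie algebra has degree zero, and we divide by it.

After composing with a power of the Frobenius $F$ of $\Gamma$, we may assume that the Harder--Narasimhan filtration of $\Lie G$ has strongly semistable graded pieces \cite[Theorem~2.7]{La}. Let $\mathfrak h\subset\Lie G$ be the part with positive slopes, and let $\beta=\deg\mathfrak h\geq0$. No subbundle of $\Lie G$ has degree greater than $\beta$, so $\deg Q_a\geq-\beta$ for all $a$.

The $p$-operation is a linear map $F^*\Lie G\to\Lie G$. The slopes of $F^*\mathfrak h$ are positive and those of $\Lie G/\mathfrak h$ are not, so it sends $F^*\mathfrak h$ into $\mathfrak h$. Hence $\mathfrak h$ is the Lie algebra of a finite flat subgroup $H\subset G$ of height one. The factorization $G\to G/H\to G^{(p)}$ gives an exact sequence
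\[
0\to\mathfrak h\to\Lie G\to\Lie(G/H)\to F^*\mathfrak h\to0 .
\]
Since $\deg\Lie(G/H)\leq0$, we get $\deg\omega\geq(p-1)\beta$. The hypothesis forces $\mu_g\geq0$, so
\[
\deg L_\mu\geq\mu_g(p-1)\beta-(\mu_1-\mu_g)\beta=(p\mu_g-\mu_1)\beta\geq0 .\qedhere
\]
\end{proof}

\subsection{The Hodge--Tate map}

We recall a result of Pilloni and Stroh \cite[\S1]{PS}, which rests on a theorem of Fargues. Let $\Ab(r)$ be the normalization of $\Ab$ in a connected component of the space of full level $p^r$ structures, taken over a sufficiently large finite extension of $K$. The Hodge--Tate map extends to a map $\cO^{2g}\to E/p^rE$ on $\Ab(r)$. At every $\cO_C$-point, its cokernel is killed by $p^\theta$.

\begin{lemma}\label{lem:HT}
If $\mu$ is adapted and $\mu_g\geq0$, then $L_\mu$ is $c$-nef for $c=\theta\sum_i\max(0,\mu_i-p\mu_g)$.
\end{lemma}

\begin{proof}
Take $r\geq g\theta+1$ and work on $Y\times_{\Ab}\Ab(r)$. For $a\in J$, the Hodge--Tate map induces
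\[
\textstyle\bigwedge^a\cO^{2g}\longrightarrow\det Q_a/p^r .
\]
The inverse image in $\det Q_a$ of the image of this map is $I_a\det Q_a$, for an ideal $I_a$ containing $p^r$. At every $\cO_C$-point, $I_a$ generates an ideal containing $p^{a\theta}$. Let $Z$ be the normalized blow-up of $\prod_aI_a$, let $\varphi\colon Z\to Y$ be the projection, and put $M_a=I_a\cO_Z\cdot\varphi^*\det Q_a$. The morphism $\varphi_K$ is finite and surjective.

As $Z$ is normal and $a\theta\leq r-1$, we have $p^{r-1}\in I_a\cO_Z$. So $p^r\varphi^*\det Q_a\subset pM_a$. The displayed map thus gives global sections of $M_a/pM_a$, and they generate it. Hence $M_a$ is nef.

Write $\mu=\mu'+\mu''$ with $\mu'_i=\min(\mu_i,p\mu_g)$. Both sequences are adapted, $\mu''_g=0$, and $L_{\mu'}$ is nef by Lemma~\ref{lem:nef}. The subsheaf
\[
M=\varphi^*L_{\mu'}\otimes\bigotimes_{a\in J}M_a^{\mu''_a-\mu''_{a+1}}\subset\varphi^*L_\mu
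\]
is nef. It has the required property, because $\sum_aa\theta(\mu''_a-\mu''_{a+1})=\theta\sum_i\mu''_i=c$.
\end{proof}

\subsection{End of the proof}\label{ss:end}

Suppose that $\lambda_g\geq1$. By Lemma~\ref{lem:HT}, the $\pi$-ample bundle $L_{\lambda-(1,\dots,1)}$ is nef on $Y_K$. Thus, for small $t>0$,
\[
L_\lambda-t\pi^*D'=L_{\lambda-(1,\dots,1)}+\pi^*(\omega-tD')
\]
is ample on $Y_K$. By Lemma~\ref{lem:HT} again, $L_\lambda$ is $c$-nef for $c=\theta\sum_i\max(0,\lambda_i-p\lambda_g)$. Proposition~\ref{prop:KV} and \eqref{eq:adj} show that $p^e$ kills $\HH^j(\Ab,V_\kappa(-D)/p^r)$ for $j>0$ and all $r$, with $e$ as in Theorem~\ref{th:vector}.

Return to $\Ab$ over $\Z[1/n]$, and put $T^j=\HH^j(\Ab,V_\kappa(-D))$. These modules are finitely generated, and $T^j\otimes W/p^r$ injects into the cohomology with coefficients in $W/p^r$. So $p^e$ kills $T^j\otimes\Z_{(p)}$ for $j>0$. For any $\Z[1/n]$-module $\Lambda$, the universal coefficient sequence
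\[
0\to T^j\otimes\Lambda\to\HH^j(\Ab,V_\kappa(-D)\otimes\Lambda)\to\mathrm{Tor}_1(T^{j+1},\Lambda)\to0
\]
is split exact. This proves Theorem~\ref{th:vector}.

For a scalar weight $k\geq g+2$, all $\lambda_i$ equal $k-g-1\geq1$, and $e=v_p(N(g(g+1)/2))$. As this holds for every $p\nmid n$, the integer $N(g(g+1)/2)$ kills $T^j$ for $j>0$. The same sequence gives Theorem~\ref{th:scalar}. \qed

\section{The case $k_1>pk_g$}

We prove Theorem~\ref{th:sharp}. Here $p$ is odd, we work over $W$, and $Y$ is the bundle of full flags. Let $S\subset E$ be the line $\ker(E\to Q_{g-1})$. On $Y_\F$, Verschiebung defines a partial Hasse invariant
\[
h\colon S\longrightarrow E\xrightarrow{\ V\ }F^*E\longrightarrow F^*Q_1 .
\]
It is a section of $L_\eta$, where $\eta=(p,0,\dots,0,-1)$. We shall show that high powers of $h$ vanish to too low an order along a certain curve to come from characteristic zero.

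\subsection{The Moret-Bailly curve}

Let $A_0$ be the square of a supersingular elliptic curve over $\F$. Let $\mathcal G\subset A_0\times\PP^1$ be the subgroup of height one with Lie algebra $\cO(-1)\subset\Lie A_0\otimes\cO$. The quotient $B=(A_0\times\PP^1)/\mathcal G$ has a principal polarization, and its Hodge bundle is $\cO(p)\oplus\cO(-1)$ \cite{MB}. Take the product with a constant principally polarized abelian variety of dimension $g-2$, and choose a level structure. Then
\[
E=\cO(p)\oplus\cO^{g-2}\oplus\cO(-1)
\]
on $\PP^1$. A flag with $S=\cO(p)$, $Q_1=\cO(-1)$ and trivial middle terms defines a morphism $\iota\colon\PP^1\to Y_\F$. It avoids the boundary, and
\[
\deg\iota^*L_\mu=p\mu_g-\mu_1 .
\]

The morphism $\iota$ is unramified. Indeed, if $B$ is constant along a tangent vector, then so is the isogeny $A_0\to B$, by rigidity of homomorphisms; so its kernel is constant and the vector is zero. Let $I$ be the kernel of $\iota^{-1}\cO_Y\to\cO_{\PP^1}$ in the \'etale topology, where $Y$ is the scheme over $W$. Then $\cN=I/I^2$ is a vector bundle on $\PP^1$, and $I^b/I^{b+1}=\Sym^b\cN$. There is an exact sequence
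\begin{equation}\label{eq:conormal}
0\to\cO\xrightarrow{\ p\ }\cN\to\cN_0\to0 ,
\end{equation}
where $\cN_0\subset\iota^*\Omega^1_{Y_\F}$ is the conormal bundle in the special fibre.

\begin{lemma}\label{lem:MB}
\textup{(i)} In $Y_\F$, the section $h$ vanishes to order exactly one along $\iota$.

\textup{(ii)} The bundle $\cN$ is a sum of line bundles of degree at most $2p-1$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the first de Rham cohomology of the universal abelian scheme, so that $E\subset\mathcal D$ and $\mathcal D/E=E^\vee$.

(i) The section $h$ vanishes on $\iota$ because $\deg\iota^*L_\eta=-2p$. It is the restriction to $S$ of the map $\psi\colon\mathcal D\xrightarrow{V}F^*E\to F^*Q_1$. This map is surjective, and horizontal for the Gauss--Manin connection and the canonical connection of $F^*Q_1$. Let $s$ be a local generator of $S$. At a zero of $h$, the derivative of $h$ along a tangent vector $\xi$ is $\psi(\nabla_\xi s)$. The classes of the $\nabla_\xi s$ fill out $\mathcal D/S$: vertical vectors give $E/S$, and the Kodaira--Spencer isomorphism gives $\mathcal D/E$. Hence $dh\neq0$.

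(ii) Suppose that there is a non-zero map $\cO(m)\to\cN$ with $m\geq2p$. Its image in $\cN_0$ is non-zero. The bundle $\iota^*\Omega^1_{Y_\F}$ contains $\Sym^2E$, and the quotient is filtered by line bundles of degree at most $p+1<2p$. In $\Sym^2E$, the only summand of degree at least $2p$ is $S^2=\cO(2p)$. So $m=2p$, and \eqref{eq:conormal} splits over $S^2$.

Local lifts of $\iota$ to $\PP^1_{W/p^2}$ give local splittings of \eqref{eq:conormal}. The class of this extension is therefore, up to sign, the image of the obstruction to lifting $\iota$, which lies in $\HH^1(\iota^*T_{Y_\F})$. To reach a contradiction, we show that this obstruction has non-zero image in $\HH^1(S^{-2})$.

Let $\widetilde{\mathcal D}$ be the value of the Dieudonn\'e crystal of our family on the $p$-adic completion of $\PP^1_W$. By Grothendieck--Messing theory, the image of the obstruction in $\HH^1(\sHom(E,E^\vee))$ is, up to sign, the obstruction to lifting $E$ to a subbundle of $\widetilde{\mathcal D}/p^2$. Let $o\in\HH^1(\sHom(S,\mathcal D))$ be the obstruction to lifting the inclusion $S\to\mathcal D$ to a map $\cO(p)\to\widetilde{\mathcal D}/p^2$. The class that concerns us is then, up to sign, the image of $o$ under $\mathcal D\to E^\vee\to S^\vee$.

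The crystal of $B$ is the kernel of the surjection from the crystal of $A_0$ onto that of $\mathcal G$. The latter has value $F^*\omega_{\mathcal G}=\cO_{\PP^1_\F}(p)$, and the surjection factors through $F^*\omega_{A_0}$ \cite[\S4.3]{BBM}. Thus, in homogeneous coordinates $x,y$,
\[
\widetilde{\mathcal D}=\widetilde{\mathcal D}'\oplus\cO^{2g-2},\qquad
\widetilde{\mathcal D}'=\ker\big((x^p,y^p)\colon\cO^2_{\PP^1_W}\to\cO_{\PP^1_\F}(p)\big).
\]
So $\widetilde{\mathcal D}'$ is the pullback, by multiplication by $p$ on $\cO(p)$, of the Koszul extension
\[
0\to\cO(-p)\to\cO^2\to\cO(p)\to0
\]
on $\PP^1_W$. The class of the Koszul extension in $\HH^1(\PP^1_W,\cO(-2p))$ is non-zero modulo $p$. The extension $\widetilde{\mathcal D}'$ therefore splits modulo $p$, but not modulo $p^2$.

It follows that $\mathcal D=\cO(p)\oplus\cO(-p)\oplus\cO^{2g-2}$ on $\PP^1$. The line $S$ is necessarily the first summand, and $\mathcal D\to S^\vee$ is a non-zero multiple of the projection onto the second. The class $o$ lies in $\HH^1(\sHom(S,\widetilde{\mathcal D}'/p))=\HH^1(\sHom(S,\cO(-p)))$. It is non-zero, since a lift of $S$ would split $\widetilde{\mathcal D}'$ modulo $p^2$. This is the desired contradiction.
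\end{proof}

\subsection{Forms that do not lift}

Choose a rational number $a$ slightly larger than $\gamma/(2p)$, and put $\mu=\kappa-a\eta$. Then $p\mu_g-\mu_1=2pa-\gamma$, so
\[
0<p\mu_g-\mu_1<a .
\]
The sequence $\mu$ is strictly decreasing. For $g\geq3$ this is our hypothesis, and for $g=2$ it follows from $k_1-k_2\geq\gamma>(p+1)\gamma/(2p)$.

For small rational $u>0$, the $\Q$-line bundle $L_\mu-u\omega$ is $\pi$-ample, and nef by Lemma~\ref{lem:nef}. Hence $L_\mu-t\pi^*D'$ is ample for small $t>0$. For $m$ sufficiently divisible there is thus a section $f\in\HH^0(Y,L_{m\mu}(-D))$ with $\iota^*f\neq0$.

We claim that the cusp form $h^{ma}f$ over $\F$, of weight $m\kappa$, does not lift to $W$. By Lemma~\ref{lem:MB}(i), it vanishes to order exactly $ma$ along $\iota$ in $Y_\F$. A lift would vanish to some order $b\leq ma$ along $\iota$ in $Y$. Its leading term would be a non-zero section of $\Sym^b\cN\otimes\iota^*L_{m\kappa}$. By Lemma~\ref{lem:MB}(ii), every summand of this bundle has degree at most
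\[
ma(2p-1)+m(p\mu_g-\mu_1-2pa)=m(p\mu_g-\mu_1-a)<0 .
\]
This proves the claim.

Finally, suppose that $p^{r-1}$ divides $ma$. The $ma$-th powers of local lifts of $h$ agree modulo $p^r$, so they glue to a section $h_r$ of $L_{ma\eta}/p^r$. The obstruction $\partial_r(h_rf)$ lies in $\HH^1(\Ab,V_{m\kappa}(-D))\otimes W$. It is killed by $p^r$, and
\[
p^{r-1}\partial_r(h_rf)=\partial_1(h^{ma}f)\neq0 .
\]
So it has order exactly $p^r$. As $W$ is faithfully flat over $\Z_{(p)}$, Theorem~\ref{th:sharp} follows. \qed

\begin{thebibliography}{BBM}
\bibitem[Al]{Al} T.~Alexandre, \emph{Vanishing results for the coherent cohomology of automorphic vector bundles over the Siegel variety in positive characteristic}, Algebra Number Theory 19 (2025), 143--193.
\bibitem[BBM]{BBM} P.~Berthelot, L.~Breen, W.~Messing, \emph{Th\'eorie de Dieudonn\'e cristalline II}, Lecture Notes in Math.~930, 1982.
\bibitem[Bh1]{Bh1} B.~Bhatt, \emph{Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.
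\bibitem[Bh2]{Bh2} B.~Bhatt, \emph{Aspects of $p$-adic Hodge theory}, lecture notes, 2025.
\bibitem[BMS]{BMS} B.~Bhatt, M.~Morrow, P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).
\bibitem[DI]{DI} P.~Deligne, L.~Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987).
\bibitem[EV]{EV} H.~Esnault, E.~Viehweg, \emph{Lectures on vanishing theorems}, DMV Seminar 20, Birkh\"auser, 1992.
\bibitem[FC]{FC} G.~Faltings, C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem[GM]{GM} A.~Ghitza, S.~Mullane, \emph{Cohomological vanishing on Siegel modular varieties and applications to lifting Siegel modular forms}, arXiv:1403.2451.
\bibitem[IY]{IY} R.~Ishizuka, S.~Yoshikawa, \emph{Hodge--Tate splitting and Akizuki--Nakano vanishing in positive characteristic}, arXiv:2609.00567.
\bibitem[LP]{LP} K.-W.~Lan, L.~Pan, \emph{Some vanishing results for the rational completed cohomology of Shimura varieties}, arXiv:2603.27932.
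\bibitem[LS1]{LS1} K.-W.~Lan, J.~Suh, \emph{Liftability of mod $p$ cusp forms of parallel weights}, Int. Math. Res. Not. (2011).
\bibitem[LS2]{LS2} K.-W.~Lan, J.~Suh, \emph{Vanishing theorems for torsion automorphic sheaves on general PEL-type Shimura varieties}, Adv. Math. 242 (2013).
\bibitem[La]{La} A.~Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).
\bibitem[MB]{MB} L.~Moret-Bailly, \emph{Familles de courbes et de vari\'et\'es ab\'eliennes sur $\PP^1$}, Ast\'erisque 86 (1981).
\bibitem[Pe]{Pe} A.~Petrov, \emph{Non-decomposability of the de Rham complex and non-semisimplicity of the Sen operator}, arXiv:2302.11389.
\bibitem[PS]{PS} V.~Pilloni, B.~Stroh, \emph{Cohomologie coh\'erente et repr\'esentations galoisiennes}, Ann. Math. Qu\'ebec 40 (2016), 167--202.
\bibitem[Ro]{Ro} D.~R\"ossler, \emph{On the group of purely inseparable points of an abelian variety defined over a function field of positive characteristic}, arXiv:1211.6943.
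\bibitem[Sc]{Sc} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).
\bibitem[St]{St} B.~Stroh, \emph{Rel\`evement de formes modulaires de Siegel}, arXiv:0812.3231.
\bibitem[Ya]{Ya} D.~Yang, \emph{Positivity of automorphic vector bundles on unitary Shimura varieties}, arXiv:2503.08119.
\bibitem[Yu]{Yu} X.~Yuan, \emph{Positivity of Hodge bundles of abelian varieties over some function fields}, arXiv:1808.03960.
\bibitem[Za]{Za} B.~Zavyalov, \emph{Almost coherent modules and almost coherent sheaves}, arXiv:2110.10773.
\end{thebibliography}

\end{document}
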